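\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fr}{\mathfrak r}
\newcommand{\cM}{\mathcal M}
\newcommand{\cX}{\mathcal X}
\newcommand{\cS}{\mathcal S}
\newcommand{\cK}{\mathcal K}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\id}{id}

\begin{document}

\title{Boundary actions of non-uniform lattices, shadowing, and $C^0$ local semi-rigidity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 22E40; Secondary 37B65, 37C85, 53C24}

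\begin{abstract}
We prove that the action of an irreducible higher rank lattice on a flag manifold $G/Q$ is $C^0$ locally semi-rigid, whether or not the lattice is cocompact. This settles the higher rank case of a conjecture of Connell, Islam, Nguyen and Spatzier. The distance from the semi-conjugacy to the identity is comparable to the size of the perturbation. We deduce this from a classification, valid for all lattices, of the boundary actions with the shadowing property: the only obstruction is a non-uniform rank one factor. Finally, we show that semi-rigidity fails for cusped real hyperbolic manifolds in every dimension.
\end{abstract}

\maketitle

\section{Introduction}

The action of a lattice on a boundary of its symmetric space is hard to deform. For uniform lattices and differentiable perturbations this goes back to Sullivan \cite{Su} in rank one, and to Kanai \cite{Ka} and Katok and Spatzier \cite{KS} in higher rank. Kapovich, Kim and Lee \cite{KKL} later allowed Lipschitz perturbations.

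For perturbations by homeomorphisms one can only expect a semi-conjugacy. Bowden and Mann \cite{BM} found one for closed negatively curved manifolds, and Mann, Manning and Weisman \cite{MMW1} for all hyperbolic groups. Connell, Islam, Nguyen and Spatzier \cite{CINS} treated uniform lattices in semisimple Lie groups acting on $G/Q$, and conjectured that their theorem extends to non-uniform lattices. Kim \cite{Kim} has since derived it from the meandering hyperbolicity of \cite{KKL}, and Nguyen and Weisman \cite{NW} proved its analogue for cocompact actions on Euclidean buildings.

Much less is known in the presence of cusps. In rank one the conjecture fails for $\mathrm{PSL}(2,\R)$ and $\mathrm{PSL}(2,\mathbb C)$. What survives is a relative statement, in which one assumes a semi-conjugacy on every cusp group \cite{MMW2}. In higher rank, Brown, Rodriguez Hertz and Wang \cite{BRW} proved local rigidity for non-uniform lattices among actions of class $C^r$, with $r$ above a threshold that is at least $1$. As noted in \cite{NW}, no $C^0$ result was known there, even a relative one. One difficulty is that these actions need not be expanding. For instance, every element of $\mathrm{SL}(n,\Z)$ has Jacobian at most $1$ at $[e_1]\in\R\mathrm P^{n-1}$, so the criterion of \cite{Kim} does not apply.

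Let us fix the setting. Throughout, $G$ is a connected linear semisimple Lie group without compact factors, $Q$ is a parabolic subgroup, and $F=G/Q$ carries a Riemannian distance $d$. Let $\Gamma<G$ be a lattice with a finite symmetric generating set $S$, and let $\rho_0$ be its standard action on $F$. For an action $\rho:\Gamma\to\Homeo(F)$ put
\[
d(\rho,\rho_0)=\max_{s\in S}\ \sup_{x\in F}\ d(\rho(s)x,sx).
\]
A \emph{$(\rho,\rho_0)$-semi-conjugacy} is a continuous surjection $\phi:F\to F$ with $\phi(\rho(\gamma)x)=\gamma\phi(x)$ for all $\gamma$ and $x$. The action $\rho_0$ is \emph{$C^0$ locally semi-rigid} if one exists whenever $d(\rho,\rho_0)$ is small.

After passing to the adjoint group and to a subgroup of finite index, $\Gamma$ is a product of irreducible lattices $\Gamma_i<G_i$, and $F$ is a product of flag manifolds $F_i$ of the $G_i$. We consider the condition
\begin{equation}\tag{$*$}
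\text{$F_i$ is a point whenever $G_i$ has real rank one and $\Gamma_i$ is non-uniform.}
\end{equation}
It holds for all uniform lattices, and for all irreducible lattices when $G$ has real rank at least two. Our main theorem is the following.

\begin{theorem}\label{thm:main}
Let $\Gamma$ be an irreducible lattice of higher rank, uniform or not, or more generally a lattice satisfying $(*)$. There are $\delta_0,C,r>0$ such that every action $\rho$ with $d(\rho,\rho_0)\le\delta_0$ admits a $(\rho,\rho_0)$-semi-conjugacy $\phi$ with
\[
\sup_{x\in F}d(\phi(x),x)\le C\,d(\rho,\rho_0).
\]
Moreover, $\phi$ is the only semi-conjugacy within distance $r$ of the identity.
\end{theorem}

The linear bound is optimal: any semi-conjugacy satisfies $d(\rho,\rho_0)\le C'\sup_x d(\phi(x),x)$, since the generators are Lipschitz. The Denjoy type examples of \cite{BM,CINS} show that $\phi$ need not be injective. It is injective if the perturbation is small in the Lipschitz sense, which extends the result of \cite{KKL} to non-uniform lattices.

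\begin{corollary}\label{cor:lip}
Assume $(*)$. There is a finite set $S_1\subset\Gamma$ with the following property. If $d(\rho,\rho_0)\le\delta_0$ and $d(\rho(s)x,\rho(s)x')\ge\frac34d(sx,sx')$ for all $s\in S_1$ and $x,x'\in F$, then $\phi$ is a homeomorphism. In particular, every $C^1$ action that is $C^1$ close to $\rho_0$ is topologically conjugate to $\rho_0$.
\end{corollary}

We prove more than Theorem \ref{thm:main}. A \emph{$\delta$-pseudo-orbit} is a family $(x_\gamma)_{\gamma\in\Gamma}$ in $F$ with $d(sx_\gamma,x_{s\gamma})\le\delta$ for all $s\in S$ and $\gamma\in\Gamma$. It is \emph{$\eps$-shadowed} by $\eta\in F$ if $d(\gamma\eta,x_\gamma)\le\eps$ for all $\gamma$. The action has the \emph{shadowing property} if for each $\eps>0$ there is $\delta>0$ such that all $\delta$-pseudo-orbits are $\eps$-shadowed \cite{OT}. Doucha \cite{Do} established this property for hyperbolic groups. For lattices we obtain a complete answer.

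\begin{theorem}\label{thm:shadow}
For any lattice $\Gamma<G$ and any parabolic subgroup $Q$, the following are equivalent.
\begin{enumerate}
\item Condition $(*)$ holds.
\item The action of $\Gamma$ on $G/Q$ has the shadowing property.
\item There is $C>0$ such that, for all small $\delta$, every $\delta$-pseudo-orbit is $C\delta$-shadowed.
\end{enumerate}
\end{theorem}

Condition $(*)$ cannot be dropped from Theorem \ref{thm:main} either, even for lattices that have no deformations inside $G$. The next statement extends the examples of \cite{MMW2} to all dimensions.

\begin{proposition}\label{prop:dehn}
Let $\Gamma$ be the fundamental group of a finite volume real hyperbolic $n$-manifold, $n\ge3$, having a cusp with torus cross-section. Then the action of $\Gamma$ on $\partial\mathbb H^n$ is not $C^0$ locally semi-rigid.
\end{proposition}

Every non-uniform lattice in $\mathrm{SO}(n,1)$, $n\geq 3$, has a finite index subgroup of this kind. For the remaining non-uniform rank one lattices we show that shadowing fails, but we do not decide whether they are $C^0$ locally semi-rigid.

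\subsection*{Outline of the arguments:}
We view a pseudo-orbit as a map from the thick part of the symmetric space $X$ to $F$ that varies slowly with respect to the visual metrics, and we extend it across the cusps one unit of depth at a time. At large depth, the region already covered looks like the complement of a horoball (Section \ref{sec:cusps}). The heart of the paper is Theorem \ref{thm:horo}: in higher rank, a slowly varying map on the complement of a horoball is close to a constant. It plays the role that the Hartogs phenomenon and the Koecher principle play for holomorphic functions. Since nearby constants are forced to be extremely close, the extension does not increase the error, and it can be repeated indefinitely (Section \ref{sec:main}).

To prove Theorem \ref{thm:horo} we take the largest Bruhat cell, relative to the center of the horoball, that the map visits. Maximality controls the directions transverse to the cell, and moving away from the horoball expands the directions along it. This gives exact candidates for the constant. A commutator computation in rank two shows that the candidate does not change along its own stabilizer. We then carry this information around the horoball inside generic flats. Only this last step uses higher rank.

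\section{Preliminaries I: General Results about Pseudo-orbits}

In this section a finitely generated group $\Gamma$ acts by bi-Lipschitz maps on a closed connected Riemannian manifold $F$. A $\delta$-pseudo-orbit then satisfies $d(tx_\gamma,x_{t\gamma})\le C(t)\delta$ for every $t\in\Gamma$. We say that the action \emph{expands pairs} if there are a finite set $S_1\subset\Gamma$ and $r_1>0$ such that
\[
d(x,x')\le r_1\quad\Longrightarrow\quad\max_{s\in S_1}d(sx,sx')\ge2d(x,x').
\]
Here $s$ may depend on the pair, and may contract other directions at $x$.

\begin{lemma}\label{lem:two}
If the action expands pairs, there is $C_1$ such that any two $\delta$-pseudo-orbits that stay $r_1$-close stay $C_1\delta$-close. In particular, distinct orbits do not stay $r_1$-close, and shadowing implies property (3) of Theorem \ref{thm:shadow}.
\end{lemma}

\begin{proof}
If $m=\sup_\gamma d(x_\gamma,x'_\gamma)\le r_1$, then $2m\le m+2\delta\max_{s\in S_1}C(s)$.
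\end{proof}

The passage from shadowing to semi-conjugacy is Walters' argument \cite{Wa}, adapted to group actions in \cite{CL}.

\begin{proposition}\label{prop:walters}
If the action expands pairs and has the shadowing property, then the conclusions of Theorem \ref{thm:main} and Corollary \ref{cor:lip} hold.
\end{proposition}

\begin{proof}
Let $\delta=d(\rho,\rho_0)$ be small. For $x\in F$ the family $(\rho(\gamma)x)_\gamma$ is a $\delta$-pseudo-orbit, so it is $C_1\delta$-shadowed by a point $\phi(x)$. No other point $r_1/2$-shadows it. This uniqueness shows that $\phi$ is equivariant, that its graph is closed, and that it is the only equivariant map within $r_1/2$ of the identity. Being homotopic to the identity, $\phi$ is surjective.

Under the hypothesis of Corollary \ref{cor:lip}, suppose $\phi(x)=\phi(x')$. Then $m=\sup_\gamma d(\rho(\gamma)x,\rho(\gamma)x')$ is at most $2C_1\delta\le r_1$. Hence $m\ge\frac32m$, and $x=x'$.
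\end{proof}

\begin{lemma}\label{lem:red}
The conjunction of pair expansion and shadowing passes from a finite index subgroup to the whole group, and from actions of $\Gamma_i$ on $F_i$ to the action of $\prod\Gamma_i$ on $\prod F_i$.
\end{lemma}

\begin{proof}
Pair expansion is clear in both cases; for products, use the maximum metric. If $\Gamma'<\Gamma$ has finite index, shadow the restriction of a pseudo-orbit to $\Gamma'$, and write each element of $\Gamma$ as $t\gamma'$ with $t$ in a fixed finite set. For a product, the $i$-th coordinate of a $\delta$-pseudo-orbit is $C_1\delta$-shadowed along each coset of $\Gamma_i$. The shadowing points of adjacent cosets have $(2C_1+1)\delta$-close $\Gamma_i$-orbits, so they coincide.
\end{proof}

\section{Preliminaries II: Symmetric Spaces and Flag Manifolds}

From now on $G$ has trivial center. Let $G=NAK$ be an Iwasawa decomposition, $M=Z_K(A)$, and $N^-$ the group opposite to $N$. Let $X=G/K$, with base point $o$ and the Killing metric. We identify $\fa$ with its dual, and write $\Sigma$ for the restricted roots, $W$ for the Weyl group and $\fa^+$ for the closed positive chamber. For an indivisible root $\beta$, put $U_\beta=\exp(\fg_\beta+\fg_{2\beta})$. For unipotent $u$ we write $|u|=\|\log u\|$, using a Euclidean norm in which the root spaces are orthogonal. See \cite{Eb} for background.

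\subsection{Horofunctions}
For a unit vector $\chi\in\fa^+$, define $f_\chi(n\exp(h)o)=\chi(h)$ for $n\in N$ and $h\in\fa$. A \emph{horofunction of type $\chi$} is a function $f(p)=f_\chi(gp)+\mathrm{const}$ with $g\in G$. It is minus the Busemann function of a point $c\in\partial_\infty X$, its \emph{center}. Thus $f$ is concave and $1$-Lipschitz, and it decreases along every ray that leaves its initial point at an obtuse angle to $c$.

By \cite{Ti}, some positive multiple $\lambda_j$ of the $j$-th fundamental weight is the highest weight of an irreducible representation $E_j$ of $G$ whose highest weight space is a line $\R e_j$. Write $\chi=\sum c_j\lambda_j$ with $c_j\ge0$. For suitable $K$-invariant norms, $f_\chi(go)=-\sum c_j\log\|g^{-1}e_j\|$. Hence, for fixed $g$ and all $h\in\fa$,
\begin{equation}\label{eq:flat}
f_\chi(g\exp(h)o)=\sum_jc_j\min\{\mu(h):\ g^{-1}e_j\text{ has a nonzero component of weight }\mu\}+O(1).
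\end{equation}

\subsection{Fields}
We take $d$ to be $K$-invariant and put $d_{go}(x,x')=d(g^{-1}x,g^{-1}x')$. The corresponding norms on $TF$ are written $\|\cdot\|_p$. There is $\kappa$ with $d_p\le e^{\kappa d(p,q)}d_q$ for all $p,q\in X$.

A \emph{$\delta$-field} on $Y\subset X$ is a map $\xi:Y\to F$, not assumed continuous, such that
\[
d_p(\xi(p),\xi(q))\le\delta\qquad\text{whenever }p,q\in Y\text{ and }d(p,q)\le1.
\]
It is \emph{$\eps$-shadowed} by $\eta\in F$ if $d_p(\xi(p),\eta)\le\eps$ for all $p\in Y$. When $go\in Y$, we write
\[
y(g)=g^{-1}\xi(go).
\]

\subsection{Maximal parabolic subgroups}\label{sec:max}
Let $Q=Q_\alpha\supset MAN$ be the maximal parabolic subgroup attached to a simple root $\alpha$. Define $\omega\in\fa$ by $\alpha(\omega)=1$ and $\alpha'(\omega)=0$ for the other simple roots. The $A$-fixed points of $F$ are the points $\eta=wQ$ with $w\in W$, and we put $h_\eta=w\omega$.

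The stabilizer $Q_\eta$ of $\eta$ has nilradical $\fr_\eta=\sum_{\beta(h_\eta)>0}\fg_\beta$. We say that a property holds for \emph{generic} $n\in Q_\eta$ if it holds on an open dense set. This is the case for any nonempty Zariski open condition, because parabolic subgroups are Zariski connected.

The map $Y\mapsto\exp(Y)\eta$ identifies $\sum_{\beta(h_\eta)<0}\fg_\beta$ with a Zariski open set $O_\eta\subset F$. In this chart, $\exp(h)$ is a linear contraction for every $h$ in the cone
\[
\cS_\eta=\{h\in\fa:\ \beta(h)>0\text{ for all roots with }\beta(h_\eta)>0\}.
\]

\begin{lemma}\label{lem:attract}
Let $-H\in\cS_\eta$, let $\cK\subset O_\eta$ be compact, and let $\eps>0$. There are $\delta,t_0>0$ with the following property. Let $\xi$ be a $\delta$-field defined on the segment $\{g\exp(tH)o:0\le t\le t_1\}$, where $t_1\ge t_0$. If $y(g)\in\cK$, then $d(y(g\exp(t_1H)),\eta)\le\eps$.
\end{lemma}

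\begin{proof}
Cut the segment into pieces of length between $1/2$ and $1$. In the chart $O_\eta$, each piece changes $y$ by a uniform linear contraction, up to an error $O(\delta)$.
\end{proof}

If an open Weyl chamber $\mathcal C$ lies in $\cS_\eta$, then $h_\eta\in\overline{\mathcal C}$, and exactly one simple root $\alpha_*$ of $\mathcal C$ is positive on $h_\eta$. Let $w_*$ be the reflection in $\alpha_*$. We need two standard facts.
\begin{enumerate}
\item[(F1)] The ideal generated by $\fg_{\alpha_*}$ in the Lie algebra of $Q_\eta$ is $\fr_\eta$.
\item[(F2)] Every $Q_\eta$-orbit in $F$ other than $\{\eta\}$ has $w_*\eta$ in its closure.
\end{enumerate}
The first holds because the simple root spaces generate the sum of the positive ones. The second holds because closures of Bruhat cells are given by the Bruhat order \cite[\S3]{BT}, and $w_*$ lies below every nontrivial minimal coset representative.

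\section{Shadowing outside a Horoball}\label{sec:horo}

Write $Q=\bigcap_{\alpha\in\Theta}Q_\alpha$. A compact set $\cX$ of unit vectors in $\fa^+$ is \emph{admissible} if none of its elements is a multiple of a root in $\Theta$. A simple root lies in $\fa^+$ only if it is the root of a rank one factor, so this is a condition on such factors alone.

\begin{theorem}\label{thm:horo}
Let $\cX$ be admissible. Let $\Omega$ be either $X$ or a set $\{f\le0\}$, where $f$ is a horofunction of type in $\cX$.
\begin{enumerate}
\item For every $\eps>0$ there is $\delta>0$, depending only on $\eps$, $G$, $Q$ and $\cX$, such that every $\delta$-field on $\Omega$ is $\eps$-shadowed.
\item For every nonzero $Y\in TF$ we have $\sup_{p\in\Omega}\|Y\|_p=\infty$.
\end{enumerate}
\end{theorem}

Until the last two paragraphs of this section, $Q=Q_\alpha$ is maximal and $\Omega\ne X$. After a translation we have
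\[
\Omega=\{f_\chi\le0\}=NA_\chi o,\qquad A_\chi=\{\exp h:\chi(h)\le0\},\qquad\chi\in\cX.
\]
Fix a $\delta$-field $\xi$ on $\Omega$, with $\delta$ small. We write $x\approx x'$ if the distance from $x$ to $x'$ is bounded by a quantity that tends to $0$ with $\delta$, uniformly in $\chi$, $\xi$ and the points of $\Omega$ involved.

Elements of $NA_\chi$ are called \emph{frames}. If $g$ and $gb$ are frames, with $b$ in a fixed compact subset of $NA$, then $go$ and $gbo$ are joined in $\Omega$ by a path of bounded length: move first along $A$ and then along $N$. Therefore
\begin{equation}\label{eq:frame}
y(gb)\approx b^{-1}y(g).
\end{equation}

\subsection{The largest visible cell}
For an $A$-fixed point $\eta$, let $N'=N\cap Q_\eta$. Let $V\subset N$ and $V^-\subset N^-$ be the subgroups corresponding to the positive and to the negative roots $\beta$ with $\beta(h_\eta)<0$. Then $(v,v')\mapsto vv'\eta$ is a diffeomorphism $V\times V^-\to O_\eta$, and $N\eta=V\eta$.

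If $v'\ne e$, the cell $Nv'\eta$ is different from $N\eta$. It is $A$-invariant and $A$ contracts $v'$, so it has $N\eta$ in its closure. It therefore has larger dimension.

Put $K_\eta=\{vv'\eta:|v|,|v'|\le1\}$, and call $\eta$ \emph{visible} if $y(g)\in K_\eta$ for some frame $g$. Finitely many sets $n\cdot\operatorname{int}K_\eta$, with $n\in N$ and $\eta$ fixed by $A$, cover $F$. So by \eqref{eq:frame} some $\eta$ is visible. \emph{Fix a visible $\eta$ for which $\dim N\eta$ is maximal.}

\begin{lemma}\label{lem:trans}
If $g$ is a frame and $y(g)=vv'\eta\in K_\eta$, then $y(g)\approx v\eta$.
\end{lemma}

\begin{proof}
Given $\eps>0$, the compact set $\{vv'\eta\in K_\eta:|v'|\ge\eps\}$ is covered by finitely many sets $n\cdot\operatorname{int}K_{\eta'}$ with $\dim N\eta'>\dim N\eta$. If $y(g)$ lay in it and $\delta$ were small enough, then \eqref{eq:frame} would make one of these $\eta'$ visible.
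\end{proof}

Our candidates for the shadowing point are the points $\tau\eta$, with $\tau$ in the set
\[
\cM=\{\tau\in N:\ y(\tau a)\in K_\eta\text{ for all }a\in A_\chi\}.
\]

\begin{lemma}\label{lem:M}
The set $\cM$ is nonempty. For $\tau\in\cM$ and $a\in A_\chi$ the following hold.
\begin{enumerate}
\item $y(\tau a)\approx\eta$.
\item If $u\in N'$ and $|a^{-1}ua|\le1$, there is $v\in V$ with $\tau uv\in\cM$ and $a^{-1}va\approx e$.
\item If $v\in V$, $\tau v\in\cM$ and $|a^{-1}va|\le1$, then $v=e$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $h_0\in\fa$ with $\beta(h_0)\ge1$ for all positive roots, and let $a_0=\exp(-h_0)$. We first claim:
\begin{quote}
if $\tau\in N$, $a\in A_\chi$ and $y(\tau aa_0^k)\in K_\eta$ for all $k\ge1$, then $y(\tau b)\approx\eta$ for all $b\in A_\chi$.
\end{quote}
Go from $aa_0^k$ to $b$ in $k$ equal steps $\exp(h)$. By convexity we stay in $A_\chi$. For large $k$ the vector $h$ is close to $h_0$, so $v\mapsto\exp(-h)v\exp(h)$ at least halves norms in $V$. Suppose $y(g)=vv'\eta\in K_\eta$ at some frame $g$ along the way. Lemma \ref{lem:trans} and \eqref{eq:frame} give $y(g\exp h)\approx\exp(-h)v\exp(h)\eta$. So $y$ stays in $K_\eta$, and its $V$-coordinate is at least halved at each step, up to an error that tends to $0$ with $\delta$. Letting $k\to\infty$ proves the claim, and with it (1).

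Next let $g_0=na$ be any frame with $y(g_0)\in K_\eta$. Inductively, let $v_k$ be the $V$-coordinate of $y(g_k)$, and put $g_{k+1}=g_kv_ka_0$. By Lemma \ref{lem:trans} we have $y(g_kv_k)\approx\eta$, and so $y(g_{k+1})\approx\eta$. Thus the construction continues, with $v_k\approx e$ uniformly for $k\ge1$. The product
\[
v_\infty=v_0(a_0v_1a_0^{-1})(a_0^2v_2a_0^{-2})\cdots
\]
converges in $V$, and $v_\infty\approx v_0$. For $k\ge1$ we have $g_0v_\infty a_0^k=g_kb_k$ with $b_k\approx e$. By the claim, $n(av_\infty a^{-1})\in\cM$. So $\cM\ne\varnothing$. In the situation of (2), take $g_0=\tau ua$. Then $y(g_0)\approx(a^{-1}ua)^{-1}\eta=\eta$, so $v_0\approx e$, and (2) follows.

For (3), suppose $v\ne e$. Replacing $a$ by $a\exp(-th_0)$ for some $t\ge0$, we may assume $|a^{-1}va|=1$. Then $\eta\approx y(\tau va)\approx(a^{-1}va)^{-1}\eta$, which is impossible for small $\delta$.
\end{proof}

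\subsection{Invariance under the stabilizer}

\begin{proposition}\label{prop:inv}
$\cM N'=\cM$.
\end{proposition}

\begin{proof}
Call an indivisible root $\beta$ of $N'$ \emph{good} if $\cM U_\beta=\cM$. We must show that all of them are good. For $\tau\in\cM$ and $u\in U_\beta$ with $|u|\le1$, let $v=v(\tau,u)\in V$ be given by Lemma \ref{lem:M}(2) with $a=e$. If $v$ is always trivial, then $\beta$ is good.

\emph{Step 1: reduction to rank two.} Lemma \ref{lem:M}(2) gives an element $v_h$ for each $h$ in the convex set
\[
\{h\in\fa:\ \chi(h)\le0,\ |\exp(-h)u\exp(h)|\le1\}.
\]
By Lemma \ref{lem:M}(3), $v_h$ is locally constant in $h$. So $v_h=v$, and on this whole set
\begin{equation}\label{eq:box}
|\exp(-h)v\exp(h)|\le1.
\end{equation}
The set contains the cone $\{\chi\le0,\ \beta\ge0\}$. Hence, if $\log v$ has a nonzero component in $\fg_\nu$, then $\nu\ge0$ on that cone. This means that $\nu=b\beta-b'\chi$ with $b,b'\ge0$.

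Now $\nu(h_\eta)<0\le\beta(h_\eta)$, so $\nu$ is not proportional to $\beta$. Also $\langle\nu,\chi\rangle\ge0$, since $\nu$ is a positive root. It follows that $\beta$ lies \emph{strictly between} $\nu$ and $\chi$, that is, in the open two-dimensional cone they span. In particular, $\beta$ is good unless it lies strictly between $\chi$ and some root of $V$.

Suppose that some $\beta$ is not good, and choose it with the smallest angle to $\chi$. Let $\nu$ be as above, and let $E$ be the plane spanned by $\beta$ and $\chi$. The angle from $\nu$ to $\chi$ is at most $\pi/2$, so $\langle\nu,\beta\rangle>0$. Thus $\Sigma\cap E$ is an irreducible root system of rank two.

List its indivisible positive roots $\beta_1,\dots,\beta_m$ in angular order, with $\nu$ coming before $\beta$. Here $m\in\{3,4,6\}$, and consecutive roots make an angle $\pi/m$. Write $\beta=\beta_j$ and $U_k=U_{\beta_k}$. Since $\langle\beta_1,\chi\rangle\ge0$, we have $(j-1)\pi/m<\pi/2$. Therefore
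\begin{equation}\label{eq:j}
j=2,\qquad\text{or}\qquad j=3\text{ and }m=6.
\end{equation}
By linearity, every $\beta_k$ with $k>j$ is positive on $h_\eta$, so it is a root of $N'$. It is also good. If it does not come after $\chi$, this follows from the choice of $\beta$. If it comes after $\chi$, it follows from the fact that all roots of $V$ in $E$ come before $\beta$. So $\cM$ is right invariant under $U_+=U_{j+1}\cdots U_m$.

We have $v\in U_1\cdots U_{j-1}$. Write $v=v_2v_1$ with $v_i\in U_i$, where $v_2=e$ if $j=2$. We will use the following remark twice.
\begin{equation}\label{eq:double}
\text{If $v'\in V$, $|v'|\le1$ and $uv\in U_+v'U_+$, then $v'=e$.}
\end{equation}
Indeed, if $uv=u_1v'u_2$, then both $\tau u_1$ and $\tau u_1v'$ lie in $\cM$, and Lemma \ref{lem:M}(3) applies.

\emph{Step 2: $v_1=e$.} The following computation is familiar from the theory of Moufang polygons \cite{TW}. Suppose $v_1\ne e$. By the rank one Bruhat decomposition, $v_1=z\dot wz'$, where $z,z'\in U_{-\beta_1}$ and $\dot w\in N_G(A)$ induces the reflection in $\beta_1$. This reflection sends $\beta_k$ to $\beta_{m+2-k}$ for $k\geq 2$. The group $U_{-\beta_1}$ normalizes both $U_+$ and $U_2\cdots U_m$. Since $m+1-j\ge j$ by \eqref{eq:j}, we get
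\[
U_+\cdot v_1U_+v_1^{-1}=z\,\big(U_+\cdot U_2\cdots U_{m+1-j}\big)\,z^{-1}=U_2\cdots U_m.
\]
This group contains $uv_2$. Hence $uv\in U_+v_1U_+$, contradicting \eqref{eq:double}. This finishes the proof when $j=2$.

\emph{Step 3: type $G_2$.} It remains to treat $m=6$ and $j=3$. We now know that $v(\tau,u)\in U_2$ for all $\tau$ and $u$. The group $U_3$ commutes with $U_2$ and with $U_4$.

Suppose that $\beta_2$ is short, so that $\beta_3=\beta_2+\beta_4$. If $v=\exp Y\ne e$, then $\operatorname{ad}Y:\fg_{\beta_4}\to\fg_{\beta_3}$ is onto, by the representation theory of $\mathfrak{sl}_2$. Choose $Z\in\fg_{\beta_4}$ with $[Y,Z]=\log u$. Then $uv=\exp(-Z)v\exp(Z)$, contradicting \eqref{eq:double}.

Suppose that $\beta_2$ is long, so that $\beta_2(\beta_3^\vee)=3$. Applying \eqref{eq:box} with $h=\frac12(\log|u|)\beta_3^\vee$ gives $|v(\tau,u)|\le|u|^{3/2}$. Write $u=u_0^k$ with $|u_0|=|u|/k$, and apply this estimate $k$ times in succession. We obtain $\tau uv'\in\cM$ with $v'\in V\cap U_2$ and $|v'|\le k\cdot k^{-3/2}$. For large $k$, Lemma \ref{lem:M}(3) gives $v'=v$. Hence $v=e$.

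So $\beta$ is good in every case, a contradiction.
\end{proof}

\subsection{Generic flats}\label{sec:flats}
For each $A$-fixed point $\eta$ we now choose some vectors in $\fa$. They depend on $\cX$, but not on $\chi$ or $\delta$. A dominant vector is a nonnegative combination of simple roots, so admissibility gives
\begin{equation}\label{eq:adm}
\chi(h)<0\quad\text{if $\chi\in\cX$, $\alpha(h)\le0$, and $\alpha'(h)<0$ for all simple $\alpha'\ne\alpha$.}
\end{equation}
Choose $H\in\fa$ such that
\begin{enumerate}
\item[(a)] $\beta(H)<0$ for every positive root $\beta$ with $\beta(h_\eta)\le0$;
\item[(b)] $\chi(H)<0$ for every $\chi\in\cX$;
\item[(c)] $\beta(H)>0$ for some root $\beta$ with $\beta(h_\eta)>0$.
\end{enumerate}
If $V\ne\{e\}$, any $H$ in the interior of $-\fa^+$ will do. Otherwise $h_\eta=\omega$. In that case take $\alpha'(H)=-1$ for simple $\alpha'\ne\alpha$, and take $\alpha(H)$ small and positive; then (b) follows from \eqref{eq:adm} and the compactness of $\cX$.

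These conditions are open, so we may assume that the line $H(s)=H-sh_\eta$ crosses walls one at a time. By (c), it enters $-\cS_\eta$ at some time $s_*>0$. It enters through a chamber $-\mathcal C$ with $\mathcal C\subset\cS_\eta$. Let $\alpha_*$ and $w_*$ be as in Section \ref{sec:max}. Then $H_*=H(s_*)$ lies on the wall $\alpha_*=0$ and on no other.

Let $w\in W$ send $\overline{\mathcal C}$ to $\fa^+$, so that $w\alpha_*=\alpha$. By \eqref{eq:adm}, $\chi(wH_*)<0$ for all $\chi\in\cX$. Fix $H_1=H(s_1)$, with $s_1\in(0,s_*)$ so close to $s_*$ that $H_1\in-w_*\mathcal C$ and
\begin{equation}\label{eq:angle}
\chi(wH_*)/\|H_*\|+\angle(H_1,H_*)<0\qquad\text{for all }\chi\in\cX.
\end{equation}
Put $\zeta=w_*\eta$. Then $\zeta\ne\eta$, $-H_1\in\cS_\zeta$, and $\alpha_*(H_1)>0$.

\begin{lemma}\label{lem:flat}
For generic $n\in Q_\eta$ and every $h\in\fa$, the segment $\{n\exp(h+tH(s))o:0\le s\le s_1\}$ lies in $\Omega$ for all large $t$.
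\end{lemma}

\begin{proof}
Let $E_j'$ be the span of $Q_\eta e_j$, and let $\Lambda_j$ be its set of weights. For generic $n$, all these weights occur in $n^{-1}e_j$. By \eqref{eq:flat} it therefore suffices to show that the function
\[
\Phi(h)=\sum_jc_j\min_{\mu\in\Lambda_j}\mu(h)
\]
is negative at $H(s)$ for all $s\ge0$. This function is concave, positively homogeneous, and invariant under the stabilizer $W_\eta$ of $h_\eta$ in $W$. Also $\Phi\le\chi$, since $\lambda_j\in\Lambda_j$.

If $\Phi(h_\eta)\ge0$, then $\Phi(H(s))\le\Phi(H)-s\Phi(h_\eta)\le\chi(H)<0$.

Assume now that $\Phi(h_\eta)<0$, and write $H(s)=H^\perp+bh_\eta$ with $H^\perp\perp h_\eta$. The group $W_\eta$ fixes no nonzero vector of $h_\eta^\perp$, so averaging over it gives $\Phi(H(s))\le\Phi(bh_\eta)$. This settles the case $b>0$.

Each $E_j'$ contains a nonzero vector killed by $\fr_\eta$, and such vectors lie in the top eigenspace of $h_\eta$ in $E_j$. The top eigenvalue is nonnegative, and is positive unless $h_\eta$ acts trivially on $E_j$. Since $\Phi(h_\eta)<0$, there is an index $i$ with $c_i>0$ such that $h_\eta$ has a negative eigenvalue on $E_i'$. It follows that $\Phi(-h_\eta)<0$, which settles the case $b<0$. It also follows that $\fr_\eta$ acts nontrivially on $E_i'$.

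Finally let $b=0$. By (a), no root in $h_\eta^\perp$ vanishes on $H^\perp$, so the $W_\eta$-orbit of $H^\perp$ spans $h_\eta^\perp$. Hence $\min_{\mu\in\Lambda_j}\mu(H^\perp)\le0$, with equality only if $\Lambda_j\subset\R h_\eta$. So if $\Phi(H^\perp)=0$, then $\Lambda_j\subset\R h_\eta$ whenever $c_j>0$, and in particular $\chi\in\R h_\eta$. By (F1), $\fg_{\alpha_*}$ acts nontrivially on $E_i'$. Thus $\alpha_*$ is a difference of two elements of $\Lambda_i$, and $\alpha_*\in\R h_\eta$. Applying $w$ gives $\alpha\in\R\omega$. Then $W$ preserves the line $\R\alpha$, so $\chi\in\R h_\eta=\R\alpha$. This contradicts admissibility.
\end{proof}

\subsection{End of the proof}
Return to the field $\xi$ and the visible point $\eta$. After translating by an element of $N$, we may assume that $e\in\cM$. Then $N'\subset\cM$ by Proposition \ref{prop:inv}.

\begin{lemma}\label{lem:far}
For generic $n\in Q_\eta$ and every $h\in\fa$, we have $y(n\exp(h+tH_1))\approx\eta$ for all large $t$.
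\end{lemma}

\begin{proof}
A generic $n$ can be written as $uman^-$, with $u\in N'$, $m\in M$, $a\in A$ and $n^-\in Q_\eta\cap N^-$. By (a),
\[
n\exp(h+tH)=ua\exp(h+tH)\,m\,e_t,\qquad\text{where }e_t\to e\text{ as }t\to\infty.
\]
By (b), $a\exp(h+tH)\in A_\chi$ for large $t$. Since $u\in\cM$ and $m$ fixes $\eta$, Lemma \ref{lem:M}(1) gives $y(n\exp(h+tH))\approx\eta$. Now apply Lemma \ref{lem:attract} along the segment of Lemma \ref{lem:flat}. Its direction is $-h_\eta$, and $h_\eta\in\cS_\eta$.
\end{proof}

Let $N_1$ be the unipotent group corresponding to the roots that are positive on $H_1$. For $n\in G$, write $n\in k(n)AN_1$ with $k(n)\in K$.

\begin{lemma}\label{lem:ray}
For every $\eps>0$ there is a compact set $\cK\subset O_\zeta$ with the following property. Let $c$ be the center of a horofunction of type in $\cX$, and let $x\in F$ satisfy $d(x,\eta)\ge\eps$. Then, for all $n$ in some nonempty open subset of $Q_\eta$, we have $k(n)^{-1}x\in\cK$, and the ray $k(n)\exp(tH_1)o$ leaves $o$ at an obtuse angle to $c$.
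\end{lemma}

\begin{proof}
The pairs $(c,x)$ form a compact set. So it suffices to find, for each pair, one $n$ that satisfies the two open conditions obtained by replacing $\cK$ with $O_\zeta$.

The set $O_\zeta$ is $AN_1$-invariant, so the first condition says that $n^{-1}x\in O_\zeta$. It is Zariski open, and it is nonempty by (F2). So it holds for generic $n$.

Let $c_*$ be the endpoint of the ray $\exp(tH_*)o$. Since $H_*\in-\overline{\mathcal C}$, the Bruhat decomposition shows that $Q_\eta c_*$ is dense in $Gc_*$. If $c$ has type $\chi$, then $Gc_*$ contains a point whose angle to $c$ at $o$ has cosine $\chi(wH_*)/\|H_*\|$. The group $AN_1$ fixes $c_*$, so the ray from $o$ to $nc_*$ is $k(n)\exp(tH_*)o$. By \eqref{eq:angle}, the second condition therefore holds on a nonempty open set.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:horo}]
(1) We show that $\eta$ $\eps$-shadows $\xi$ when $\delta$ is small. Suppose that $d_p(\xi(p),\eta)\ge\eps$ for some $p\in\Omega$. Write $p=go$ with $g\in Q_\eta$, so that $d(y(g),\eta)\ge\eps$. Apply Lemma \ref{lem:ray} to $x=y(g)$ and to the center of $f_\chi\circ g$. Choose $n$ there so that $gn$ satisfies the conclusions of Lemmas \ref{lem:flat} and \ref{lem:far}, and put $k=k(n)$.

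The ray $gk\exp(tH_1)o$ starts at $p$ and stays in $\Omega$, because $f_\chi$ decreases along it. Moreover $y(gk)\in\cK$. For $\delta$ small in terms of $\eps$, Lemma \ref{lem:attract} gives
\[
d(y(gk\exp(tH_1)),\zeta)\le d(\eta,\zeta)/3\qquad\text{for all large }t.
\]
On the other hand $k=n\exp(h)n_1$ with $h\in\fa$ and $n_1\in N_1$. So $gk\exp(tH_1)=gn\exp(h+tH_1)e_t$ with $e_t\to e$. Lemma \ref{lem:far} now gives $y(gk\exp(tH_1))\approx\eta$ for large $t$, a contradiction.

(2) Translating by $N$, we may assume that $Y$ is based at an $A$-fixed point $\eta$. The Killing form identifies $T_\eta F$ with the dual of $\fr_\eta$. By (F1), for generic $n\in Q_\eta$ the vector $n^{-1}Y$ has a nonzero component in $\fg_{-\alpha_*}$. So the norm of $Y$ at $n\exp(tH_1)o$ is at least a positive multiple of $e^{t\alpha_*(H_1)}$. These points lie in $\Omega$ for large $t$, by Lemma \ref{lem:flat}.

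Now let $Q$ be arbitrary. The manifold $F$ embeds equivariantly in $\prod_{\alpha\in\Theta}G/Q_\alpha$, so (2) follows at once. For (1), shadow each projection of $\xi$ by a point $\eta_\alpha\in G/Q_\alpha$. These points are vertices of the Tits building, and we must show that they span a simplex. Buildings are flag complexes, so it suffices to show that any two of them are incident. Two vertices lie at infinity in a common flat $gAo$. This flat meets $\Omega$: by the Bruhat decomposition it contains a ray along which $f_\chi$ has nonzero asymptotic slope, and a nonconstant concave function on a flat is unbounded below. If $gao\in\Omega$, then $(ga)^{-1}(\eta_\alpha,\eta_{\alpha'})$ is one of the finitely many $A$-fixed pairs, and it is close to an incident pair. For small $\delta$ it is therefore incident.

Finally let $\Omega=X$. Apply what we have proved to $G\times\mathrm{PSL}(2,\R)$, with $\chi$ in the second factor, and pull the field back from $X$.
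\end{proof}

\section{Coarse Geometry of Cusps}\label{sec:cusps}

For a lattice $\Gamma$, put $D(p)=d(p,\Gamma o)$ and $X_T=\{D\le T\}$. The next lemma is a variant of known distance estimates in Siegel sets; compare \cite{Le}.

\begin{lemma}\label{lem:cusp}
Let $\Gamma$ be irreducible and non-uniform, and let $G$ have real rank at least two. There are an admissible set $\cX$ and a constant $C_0$ with the following property. If $g_k\in G$ and $D(g_ko)\to\infty$, then there are a subsequence and a horofunction $f$ of type in $\cX$ such that, for every $R$ and all large $k$,
\[
|D(g_kp)-D(g_ko)-f(p)|\le C_0\qquad\text{for all }p\in B(o,R).
\]
\end{lemma}

\begin{proof}
By Margulis' arithmeticity theorem \cite{Ma}, $G=\mathbf G(\R)^0$ for an adjoint $\Q$-simple group $\mathbf G$, and $\Gamma$ is commensurable with $\mathbf G(\Z)$. Moving $o$ changes $D$ by a bounded amount. So we may assume that $\fa$ contains the Lie algebra $\fa_\Q$ of a maximal $\Q$-split torus, and that its closed positive chamber $\fa_\Q^+$ lies in $\fa^+$.

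Let $\cX$ be the set of unit vectors in $\fa_\Q^+$. Since $\mathbf G$ is $\Q$-simple, $\fa_\Q$ projects injectively to every simple factor of $G$. Hence no element of $\cX$ lies in a rank one factor, and $\cX$ is admissible. We use three facts from reduction theory \cite{Bo}.
\begin{enumerate}
\item[(i)] There is a finite set $\mathcal F\subset G$ of elements commensurating $\Gamma$ such that $X$ lies in a bounded neighborhood of $\Gamma\mathcal F\exp(\fa_\Q^+)o$.
\item[(ii)] $\Gamma$ meets the unipotent radical of each rational parabolic subgroup in a uniform lattice.
\item[(iii)] There is $C'$ such that $f_\chi\le C'$ on $\Gamma o$ for all $\chi\in\cX$.
\end{enumerate}
For (iii), recall that $f_\chi(go)$ is a combination, with bounded nonnegative coefficients, of functions $-\log\|g^{-1}e\|$, where $e$ is a rational highest weight vector of a rational representation. The orbit $\Gamma e$ lies in a lattice, so it stays away from $0$.

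By (i), after passing to a subsequence we have $g_k=\gamma_kc\exp(h_k)b_k$, with $\gamma_k\in\Gamma$, $c\in\mathcal F$, $h_k\in\fa_\Q^+$ and $b_k\to b$. Absorbing a bounded term into $b_k$, we may assume that each simple $\Q$-root either vanishes on all $h_k$ or tends to infinity on them. We may also assume that $\chi_k=h_k/\|h_k\|$ converges to some $\chi\in\cX$.

Since $c$ commensurates $\Gamma$, the difference $D(\gamma_kcp)-D(p)$ is uniformly bounded. All functions involved are $1$-Lipschitz. So it suffices to show that, for each $p\in X$,
\begin{equation}\label{eq:depth}
-C'-o(1)\le D(\exp(h_k)p)-\|h_k\|-f_\chi(p)\le o(1)\qquad\text{as }k\to\infty.
\end{equation}
The lemma then holds with $f(p)=f_\chi(bp)-f_\chi(bo)$.

For the lower bound, (iii) gives
\[
D(\exp(h_k)p)\ge f_{\chi_k}(\exp(h_k)p)-C'=\|h_k\|+f_{\chi_k}(p)-C'.
\]
For the upper bound, let $N_IA_IM_I$ be the Langlands decomposition of the standard rational parabolic subgroup whose Levi factor centralizes the $h_k$. Write $p=n\exp(h)mo$ accordingly, so that $f_\chi(p)=\chi(h)$. By (ii), $\exp(h_k)p$ is a $\Gamma$-translate of $n_k\exp(h_k+h)mo$, with $n_k$ in a compact subset of $N_I$. All roots of $N_I$ tend to infinity on $h_k$, so this point is at distance $o(1)$ from $\exp(h_k+h)mo$. The distance from the latter point to $o$ is
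\[
\big(\|h_k+h\|^2+d(mo,o)^2\big)^{1/2}=\|h_k\|+\chi(h)+o(1).\qedhere
\]
\end{proof}

\section{$C^0$ Local Semi-rigidity of Boundary Actions of Lattices}\label{sec:main}

\begin{theorem}\label{thm:irr}
Let $\Gamma<G$ be a torsion-free irreducible lattice. Suppose that $\Gamma$ is uniform or that $G$ has real rank at least two. Then the action of $\Gamma$ on $F$ expands pairs and has the shadowing property.
\end{theorem}

We keep these hypotheses in the next two lemmas. If $\Gamma$ is uniform, then $D$ is bounded, Lemma \ref{lem:cusp} is not needed, and we set $C_0=0$.

\begin{lemma}\label{lem:expand}
There are $T_1,R_1,r>0$ with the following property. If $T\ge T_1$, $p\in X_T$ and $d_p(x,x')\le r$, then $d_q(x,x')\ge2d_p(x,x')$ for some $q\in X_T\cap B(p,R_1)$.
\end{lemma}

\begin{proof}
Otherwise there are $T_k\to\infty$, points $g_ko\in X_{T_k}$, and pairs $x_k\ne x_k'$ with $d(x_k,x'_k)\to0$, such that
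\[
d_q(x_k,x_k')<2d(x_k,x_k')\qquad\text{for all }q\in g_k^{-1}X_{T_k}\cap B(o,k).
\]
Along a subsequence, the directions from $x_k$ to $x'_k$ converge to a unit vector $Y\in TF$. It satisfies $\|Y\|_q\le2$ for every $q$ that lies in $g_k^{-1}X_{T_k}$ for all large $k$. If $D(g_ko)$ is bounded, this holds for every $q\in X$. If not, we pass to a further subsequence, and by Lemma \ref{lem:cusp} it holds on $\{f\le-C_0\}$. Both cases contradict Theorem \ref{thm:horo}(2).
\end{proof}

\begin{lemma}\label{lem:local}
Put $L=2C_0+2$. For every $\eps>0$ and all sufficiently small $\delta>0$ the following holds. For every $R$ there is $T_2$ such that, if $T\ge T_2$, $\xi$ is a $\delta$-field on $X_T$ and $p\in X$, then the restriction of $\xi$ to $X_{T-L}\cap B(p,R)$ is $\eps$-shadowed.
\end{lemma}

\begin{proof}
Let $\delta\le\eps/2$ be small enough for Theorem \ref{thm:horo}(1) with $\eps'=e^{-\kappa}\eps/4$. Suppose that the statement fails for some $R$, with $T_k\to\infty$, fields $\xi_k$ and points $p_k=g_ko$. The sets $X_{T_k-L}\cap B(p_k,R)$ are then nonempty. So we may assume that $T_k-D(p_k)\to\ell\in[-R,\infty]$.

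If $\ell=\infty$, let $\Omega=X$. Otherwise $D(p_k)\to\infty$; take $f$ from Lemma \ref{lem:cusp}, and let $\Omega=\{f\le\ell-C_0-1\}$. In both cases, each $q\in\Omega$ satisfies $g_kq\in X_{T_k}$ for large $k$. Also $g_k^{-1}X_{T_k-L}\cap B(o,R)\subset\Omega$ for large $k$.

The pointwise limit of $g_k^{-1}\xi_k(g_kq)$ along a nonprincipal ultrafilter is a $\delta$-field on $\Omega$. It is $\eps'$-shadowed by some $\eta$. Take a finite $1$-dense subset of $\Omega\cap B(o,R)$. For infinitely many $k$, the translate of $\xi_k$ is $2\eps'$-shadowed by $\eta$ on this subset. It is then $(\delta+2e^\kappa\eps')$-shadowed on all of $\Omega\cap B(o,R)$. Since $\delta+2e^\kappa\eps'\le\eps$, this is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:irr}]
\emph{Pair expansion.} Choose $k$ with $2^k\ge2e^{\kappa T_1}$. If $d(x,x')$ is small enough, we can apply Lemma \ref{lem:expand} $k$ times with $T=T_1$, starting from $o$. We reach a point $q\in X_{T_1}\cap B(o,kR_1)$ with $d_q(x,x')\ge2^kd(x,x')$. Choose $\gamma$ with $d(q,\gamma^{-1}o)\le T_1$. Then $d(\gamma x,\gamma x')\ge2d(x,x')$, and $\gamma$ lies in a fixed finite set. So the action expands pairs. Let $r_1$ and $C_1$ be as in Lemma \ref{lem:two}.

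\emph{Fields and pseudo-orbits.} For $T\ge\max_{s\in S}d(o,so)$, a $\delta$-field $\xi$ on $X_T$ defines a $C_2\delta$-pseudo-orbit $x_\gamma=\gamma\xi(\gamma^{-1}o)$, with $C_2$ independent of $T$. Conversely, a $\delta'$-pseudo-orbit $(x_\gamma)$ comes from a $C(T)\delta'$-field on $X_T$: put $\xi(p)=\gamma^{-1}x_\gamma$, where $\gamma^{-1}o$ is an orbit point nearest to $p$.

\emph{Constants.} Let $\eps=\frac12\min(r,r_1)$. Choose $\delta$ so small that $C_1C_2\delta\le r_1/2$, and so that Lemma \ref{lem:local} and Theorem \ref{thm:horo}(1) hold for this $\eps$. Choose $k$ with $e^{\kappa(L+1)}2^{-k}r\le\delta$, and put $R=L+2+kR_1$. Finally, let $T_0$ be larger than $T_1+L$, than $\max_sd(o,so)$, and than the number $T_2$ given for this $R$.

\emph{Extension by one unit.} Let $T\ge T_0$, and let $\xi_T$ be a $\delta$-field on $X_T$. For $p\in X_{T+1}$, let $\xi_{T+1}(p)$ be a point that $\eps$-shadows $\xi_T$ on $X_{T-L}\cap B(p,R)$. We claim that $\xi_{T+1}$ is again a $\delta$-field.

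Let $p,p'\in X_{T+1}$ with $d(p,p')\le1$, and put $x=\xi_{T+1}(p)$ and $x'=\xi_{T+1}(p')$. Then $d_q(x,x')\le2\eps\le r$ for all $q\in X_{T-L}\cap B(p,R-1)$. Pick $q_0\in X_{T-L}$ within $L+1$ of $p$. Applying Lemma \ref{lem:expand} $k$ times inside $X_{T-L}$, starting from $q_0$, gives $d_{q_0}(x,x')\le2^{-k}r$. So $d_p(x,x')\le\delta$, as claimed. By construction, the pseudo-orbits of $\xi_T$ and $\xi_{T+1}$ are $\eps$-close.

\emph{Conclusion.} Let $(x_\gamma)$ be a $\delta'$-pseudo-orbit, with $C(T_0)\delta'\le\delta$ and $\delta'\le C_2\delta$. It comes from a $\delta$-field $\xi_{T_0}$ on $X_{T_0}$, and we obtain fields $\xi_T$ for all $T\in T_0+\mathbb N$. The pseudo-orbit of each $\xi_T$ is $r_1/2$-close to $(x_\gamma)$. Indeed, if this holds for $T$, then the pseudo-orbit of $\xi_{T+1}$ is $r_1$-close to $(x_\gamma)$, and Lemma \ref{lem:two} improves this to $C_1C_2\delta\le r_1/2$.

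An ultrafilter limit of the $\xi_T$ is a $\delta$-field on all of $X$. By Theorem \ref{thm:horo}, it is $\eps$-shadowed by some $\eta\in F$. The orbit of $\eta$ is then $r_1$-close to $(x_\gamma)$. By Lemma \ref{lem:two}, it is $C_1\delta'$-close.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:lip}]
By Selberg's lemma, $\Gamma$ has a torsion-free subgroup of finite index. This subgroup embeds in the adjoint group, and we may take it to be a product of irreducible lattices $\Gamma_i$. By $(*)$, for each $i$ either $F_i$ is a point or Theorem \ref{thm:irr} applies. By Lemma \ref{lem:red}, the action of $\Gamma$ expands pairs and has the shadowing property. Now apply Proposition \ref{prop:walters}.
\end{proof}

Together with Lemma \ref{lem:two}, this also proves (1)$\Rightarrow$(3) in Theorem \ref{thm:shadow}. The implication (3)$\Rightarrow$(2) is trivial.

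\section{Actions of Rank One Lattices}

\begin{proof}[Proof of (2)$\Rightarrow$(1) in Theorem \ref{thm:shadow}]
Suppose that $(*)$ fails for $i=1$. Write $X=X_1\times X'$ and $F=\partial X_1\times F'$, and let $p_\gamma$ be the projection of $\gamma^{-1}o$ to $X_1$. The set $\{p_\gamma\}$ is at finite Hausdorff distance from an orbit of $\Gamma_1$. The geodesic flow of $\Gamma_1\backslash X_1$ is ergodic. So some geodesic $\ell$ in $X_1$ has dense forward and backward orbits in the unit tangent bundle of the quotient. Let $z^\pm=\ell(\pm\infty)$, and fix $z'\in F'$.

Given $t_0\in\R$, put $z_\gamma=z^-$ if the nearest point projection of $p_\gamma$ to $\ell$ lies in $\ell((-\infty,t_0])$, and $z_\gamma=z^+$ otherwise. Let $x_\gamma=\gamma(z_\gamma,z')$. If $z_\gamma\ne z_{s\gamma}$ with $s\in S$, then the segment $[p_\gamma,p_{s\gamma}]$ has bounded length and contains a point that projects to $\ell(t_0)$. Choose $\ell(t_0)$ deep in a cusp. Then this segment is far from $\ell(t_0)$, and hence far from $\ell$. In rank one, $d_p(z^-,z^+)\to0$ as $d(p,\ell)\to\infty$. So $(x_\gamma)$ is a $\delta$-pseudo-orbit, with $\delta$ as small as we like.

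Suppose that it is $\eps$-shadowed by a point with first coordinate $z$. There are $t_k\to\infty$ such that $\ell(t_k)$ lies within a fixed distance of some $p_{\gamma_k}$. If $z\ne z^+$, then $d_{\ell(t)}(z,z^+)\to d_{\ell(0)}(z^-,z^+)>0$ as $t\to\infty$. So for $\eps$ below a threshold independent of $t_0$ we must have $z=z^+$. In the same way $z=z^-$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:dehn}]
We use the cusp closing construction of Gromov and Thurston; see \cite{Sch}. The cusp is $(\R^{n-1}/\Lambda)\times[0,\infty)$, with metric $e^{-2t}|dx|^2+dt^2$. Choose primitive elements $\lambda_k\in\Lambda$ with $|\lambda_k|\to\infty$, and cut the cusp at the height $t_k$ where $\lambda_k$ has length $4\pi$.

On the product of the disc $\{r\le3/2\}$ with $\R^{n-2}$, consider the metric
\[
dr^2+u(r)^2d\theta^2+v(r)^2|dx|^2.
\]
Here $u$ and $v$ are smooth, convex and nondecreasing. Near $r=0$ we take $u=r$ and $v$ a positive constant, and near $r=3/2$ we take $u=2v=2e^{r-3/2}$. The curvature operator is diagonal, with entries $-u''/u$, $-v''/v$, $-u'v'/(uv)$ and $-(v'/v)^2$. So the curvature is nonpositive. The group $\Lambda/\langle\lambda_k\rangle$ acts freely by rotations and translations. Gluing in the quotient gives a complete nonpositively curved manifold $M_k$, and a homomorphism $\Gamma\to\pi_1M_k$ that kills $\lambda_k$.

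Fix a base point outside the cusp, with lift $o$. The ball of radius $t_k$ about $o$ in the universal cover of $M_k$ is isometric to a hyperbolic ball. For large $k$, this isometry respects the action of $S$ wherever that makes sense. Identify the sphere at infinity with the unit tangent sphere at $o$. This gives an action $\rho_k$ of $\Gamma$ on $\partial\mathbb H^n$.

Asymptotic rays from $o$ and from $so$ stay within $d(o,so)$ of each other, by convexity. They run in the hyperbolic ball for a time that tends to infinity with $k$. Hence $d(\rho_k,\rho_0)\to0$. But $\rho_k(\lambda_k)=\id$, so a $(\rho_k,\rho_0)$-semi-conjugacy would force $\lambda_k$ to act trivially on $\partial\mathbb H^n$.
\end{proof}

\end{document}
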